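# Beyond harmonic rounding: geometric knapsack and bin packing in three and more dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

In $d$-dimensional Knapsack, a most profitable subset of given axis-parallel cuboids must be packed into a unit cube. In $d$-dimensional Bin Packing, all of them must be packed into as few unit cubes as possible. For $d\ge 3$ both problems are APX-hard. For $d\ge4$ the best published guarantees are $3^d$ for Knapsack and Caprara's asymptotic ratio of about $1.691^{d-1}$ for Bin Packing.

We improve the guarantees for both problems in every fixed dimension $d\ge3$. Up to an arbitrary $\varepsilon>0$, we obtain in polynomial time:

- asymptotic ratio $(1+o_d(1))\,(25/16)^{d-2}$ for Bin Packing, and $2.10$ in place of $2.54$ for $d=3$;
- ratio $d\,(25/16)^{d-2}+1$ for Knapsack; and
- for three-dimensional Knapsack, ratio $3$ in place of $4.25$ with unit profits, and $4$ in place of $4.79$ with arbitrary profits.

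No assumption is made on the shapes of the items or on the encoding of their sides. The main tool is a random monotone distortion of the unit interval that takes boundedly many values and leaves every subinterval room for $16/25$ copies of itself in expectation.

## 1 Introduction

We consider three packing problems whose items are axis-parallel $d$-dimensional cuboids, which may be translated but not rotated. In Knapsack the items have profits, and we maximize the profit packed into one unit cube. In Bin Packing we pack all items and minimize the number of unit cubes. In Strip Packing we pack all items into $[0,1]^{d-1}\times[0,h]$ and minimize $h$.

In the plane, much of the work on Knapsack has been directed towards approximation schemes. Grandoni, Kratsch and Wiese [12] gave a parameterized scheme for the variant with rotations. Mari, Picavet and Pilipczuk [19] gave one without rotations, for wide items with polynomially bounded sides in a knapsack of bounded aspect ratio. Kar, Khan and Wiese [17] recently obtained a PTAS for unit profits with rotations. The two parameterized schemes share a method: delete a few items to create slack along one axis, and spend the slack on rounding.

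From dimension three on, Knapsack has no PTAS unless $\mathsf P=\mathsf{NP}$ [5], and the known ratios are much larger. For $d=3$, Jansen et al. [13] improved the ratio $7+\varepsilon$ of Diedrich et al. [7] to $139/29+\varepsilon$, and to $17/4+\varepsilon$ for unit profits. For general $d$, Sharma [20] gave the ratio $3^d+\varepsilon$.

Bin Packing has no asymptotic PTAS already for $d=2$ [2]. In that case Bansal and Khan [3], building on Jansen and Prädel [15], achieved the asymptotic ratio $1.406$. For general $d$, Caprara [4] proved the asymptotic ratio $T_\infty^{d-1}+\varepsilon$ for Bin Packing and Strip Packing, where $T_\infty\approx1.691$ is the harmonic constant of Lee and Lee [18]. For $d=3$ this has been lowered to $3/2+\varepsilon$ for Strip Packing [14] and to about $2.54$ for Bin Packing [16]. We know of no published improvement for any $d\ge4$. The approximability of Bin Packing in higher dimensions is one of the ten open problems listed in the survey [6].

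**Our contribution.** We lower the base of the exponential for all three problems, and we improve the three-dimensional ratios for Knapsack and Bin Packing. The table omits $\varepsilon$, and its last four rows are asymptotic ratios. Theorems 1–3 give the formal statements.

| Problem | Previous | New |
|---|---|---|
| Knapsack, $d=3$, unit profits | $4.25$ [13] | $3$ |
| Knapsack, $d=3$ | $4.79$ [13] | $4$ |
| Knapsack, $d=4$ | $81$ [20] | $5.58$ |
| Knapsack, general $d$ | $3^d$ [20] | $d\cdot1.5625^{d-2}+1$ |
| Bin Packing, $d=3$ | $2.54$ [16] | $2.10$ |
| Bin Packing, $d=4$ | $4.84$ [4] | $3.04$ |
| Bin Packing, general $d$ | $1.691^{d-1}$ [4] | $(1+o_d(1))\,1.5625^{d-2}$ |
| Strip Packing, $d\ge4$ | $1.691^{d-1}$ [4] | $1.5625^{d-2}$ |

Caprara's algorithm rounds a side $w$ up to $1/\lfloor 1/w\rfloor$ in each of $d-1$ axes. This rounding depends only on the item, and it costs a factor $T_\infty$ per axis. Our rounding depends also on the position of the item in an optimal packing. It is used only in the analysis, which has three steps.

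- *Distortion.* In $d-1$ axes, we apply independent random monotone maps with values on a bounded grid. Some items collapse. Others become boxes that hold several copies of the item.
- *Regularization.* We round the last axis at negligible cost, so that only boundedly many box shapes remain.
- *Realization.* Boxes of the same shape are interchangeable, even across bins. Hence only the expected number of copies matters, and a linear program recovers an actual packing.

The distortion mixes three kinds of maps. Steps reproduce harmonic rounding. Doublings expand one half of the bin, in the spirit of the repacking arguments in [15]. Cuts delete a separating set of items and expand the others slightly, like the shifting and scaling in [19]. An interval that is served badly by one kind of map turns out to be served well by another.

Transforming a packing axis by axis is familiar from the conservative scales of Fekete and Schepers [10]. We also use linear grouping [11] and the Round-and-Approx framework [1, 3].

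For Knapsack in low dimension there are no other bins to exchange boxes with, and we use a second argument. We show that all surviving items, except for a set of negligible volume, fit into boundedly many boxes. The exceptions may be very profitable, so we free a slab for them, as [12] does in the plane. Classifying items by an axis in which they are short is standard; see [13, 16].

## 2 Preliminaries

**Basic terminology.** The dimension $d$ and the accuracy $\varepsilon$ are fixed. We assume that $1/\varepsilon$ is an integer that is large in terms of $d$. The notation $O(\cdot)$ hides factors depending only on $d$. A quantity is *bounded* if it is at most a computable function of $d$ and $\varepsilon$.

An *item* $i$ has rational sides $s_{i1},\dots,s_{id}\in(0,1]$ and possibly a profit $p_i\ge0$. A *bin* is a unit cube. A *packing* places items in a bin with pairwise disjoint interiors. A *layout* is a finite set of axis-parallel cuboids, called *boxes*, placed in a bin with pairwise disjoint interiors. The *shape* of a box is its vector of sides.

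The *capacity* of a shape $b$ for an item $i$ is
$$\kappa(i,b)=\prod_{j=1}^d\lfloor b_j/s_{ij}\rfloor .$$
If $\kappa(i,b)\ge1$, then
$$1/\kappa(i,b)\le 2^d\operatorname{vol}(i)/\operatorname{vol}(b).\tag{1}$$
The *load* of a set of items on $b$ is the sum of $1/\kappa(i,b)$ over the set. Items are assigned only to shapes of positive capacity.

We use the following case of the Efron–Stein inequality [8]. If a function of independent random variables changes by at most $c_t$ when the $t$-th variable is changed, then its variance is at most $\sum_t c_t^2$.

**The problems and the main results.** Put
$$\gamma=\frac{16}{25},\qquad R_d=\max\Big\{d,\ \frac{2^{d-1}d}{2d-1}\Big\}.$$
In the following statements $d\ge3$, and $c$ denotes a bounded constant.

**Theorem 1.** *Bin Packing has a randomized polynomial-time algorithm that uses, in expectation, at most $(\beta_d+\varepsilon)\mathrm{OPT}+c$ bins, where*
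$$\beta_d=\Big(\frac{25}{16}\Big)^{d-2}\frac{25d}{25d-9}+\ln\frac{25d-9}{16d}.$$
*In particular, $\beta_3<2.095$ and $\beta_4<3.035$.*

**Theorem 2.** *Let $\rho_d=\min\{R_d,\ d\,(25/16)^{d-2}\}$. Knapsack has a polynomial-time $(\rho_d+1+\varepsilon)$-approximation, and a $(\rho_d+\varepsilon)$-approximation for unit profits. In particular, $\rho_3=3$ and $\rho_4=32/7$.*

**Theorem 3.** *Strip Packing has a polynomial-time algorithm that uses height at most $((25/16)^{d-2}+\varepsilon)\mathrm{OPT}+c$.*

It suffices to prove these statements with $O(\varepsilon)$ in place of $\varepsilon$.

**Plans.** We work with fractional solutions in which an item may be counted many times in one bin.

**Definition (Plan).** A *plan* consists of finitely many layouts with nonnegative weights, together with an allocation of their boxes to items. Let $n_b$ be the weighted number of boxes of shape $b$. The allocation is given by numbers $u_{ib}\ge0$ with $\sum_i u_{ib}\le n_b$.

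The *cost* of the plan is the total weight of its layouts. Its *supply* to item $i$ is $\sum_b u_{ib}\,\kappa(i,b)$. The plan is *$K$-regular* if it uses at most $K$ shapes and all their sides are at least $1/K$.

The layout whose only box is the whole bin will be used to repair small losses. By (1), it lets us
$$\text{raise the supply to each item }i\text{ by }x_i\text{ at total cost at most }2^d\sum_i x_i\operatorname{vol}(i).\tag{2}$$

## 3 Packing into given boxes

This section provides two subroutines. The first turns regular plans into packings, without being told the plan.

**Lemma 4.** *For every fixed $K$ there is a polynomial-time algorithm that, given items with profits and a number $L$, packs a subset of the items into $(1+O(\varepsilon))L+c_K$ bins. Here $c_K$ depends only on $d,\varepsilon,K$. If some $K$-regular plan of cost at most $L$ has supplies $\sigma_i$, then the packed profit is at least $\sum_i p_i\min\{1,\sigma_i\}$.*

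The second subroutine uses exactly one bin.

**Definition (Assignment).** A *$(K,\mu)$-assignment* consists of one layout with all sides at least $1/K$, a designated axis for each box, and an assignment of some items to the boxes. Every box has load at most $1$, and each of its items has side at most $\mu$ in its designated axis.

**Lemma 5.** *For every fixed $K$ there is $\mu_0(K)>0$ with the following property. For $\mu\le\mu_0(K)$, one can compute in polynomial time a packing whose profit is at least $1-O(\varepsilon)$ times that of any $(K,\mu)$-assignment.*

Both lemmas rest on three standard facts, which we prove for completeness. The first is a form of harmonic packing; compare [4].

**Proposition 6.** *Items of load $\ell$ on a shape $b$ can be packed in polynomial time into $(1+\varepsilon)\ell+c_0$ boxes of shape $b$, where $c_0$ is bounded.*

*Proof.* Let $m$ be a large bounded integer. We first show that $e$-dimensional items with all sides at most $1/m$ and total volume $V\le1-2e/m$ fit into $[0,1]^e$. This is clear for $e=1$.

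For $e>1$, sort the items by nonincreasing last side. Split the list greedily into maximal blocks of base measure at most $1-2(e-1)/m$. By induction each block forms one layer. Every block but the last has base measure above $1-(2e-1)/m$, and each layer is no higher than any item of the preceding one. The total height is therefore at most $1/m+V/(1-(2e-1)/m)\le1$.

Now classify the given items by the numbers $k_j=\min\{m,\lfloor b_j/s_{ij}\rfloor\}$. Fix a class and let $J=\{j:k_j=m\}$. Divide each box into $k_j$ equal parts along every axis $j\notin J$.

If $J$ is empty, put one item into each resulting cell. Otherwise pack each cell along the axes in $J$, using the preceding claim. Every cell but the last is then filled to relative $|J|$-dimensional volume at least $1-(2d+1)/m$. An item has relative volume at most $\prod_{j\in J}1/\lfloor b_j/s_{ij}\rfloor$. So each of the at most $m^d$ classes uses at most $1+\varepsilon$ times its load, plus one box. ∎

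**Proposition 7.** *For fixed $K$, one can compute a polynomial-size set of shapes with the following property. Every shape with sides at least $1/K$ can be shrunk to a member of the set whose sides are still at least $1/K$, so that every capacity keeps at least a $1-\varepsilon$ fraction of its value.*

*Proof.* Let $m=2d/\varepsilon$. In axis $j$, allow the multiples of $1/(Km)$ and the numbers $ks_{ij}$ with $k\le m$. Round $b_j$ down to an allowed value $b'_j$. If $\lfloor b_j/s_{ij}\rfloor\le m$, this floor is unchanged. Otherwise
$$\lfloor b'_j/s_{ij}\rfloor\ge(1-1/m)\,b_j/s_{ij}-1\ge(1-2/m)\,b_j/s_{ij}.$$
Multiplying over the axes proves the claim. ∎

**Proposition 8.** *Suppose items are fractionally assigned to $k$ shapes, each item to a total extent of at most $1$, subject to one load bound per shape. Using only pairs of the fractional assignment, one can compute an integral assignment of no smaller profit that satisfies the load bounds after the removal of at most $k$ items.*

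*Proof.* Take an optimal vertex of the assignment program. Its number of positive variables is at most $k$ plus the number of fully assigned items. Hence at most $k$ items are split or only partly assigned. Assign each of them wholly to one of its shapes. ∎

*Proof of Lemma 4.* Try every set of at most $K$ shapes from Proposition 7 with sides at least $1/K$. A layout has at most $K^d$ such boxes, so the number of multisets of shapes to consider depends only on $d$ and $K$. To test whether a multiset fits, enumerate a separating axis and an order for each pair of boxes, and compute longest paths.

Solve a linear program with a weight for each feasible multiset and a fractional assignment of items to shapes. The total weight is at most $L/(1-\varepsilon)$, the load on $b$ is at most $n_b$, and the assigned profit is maximized. For the right set of shapes, the value is at least $\sum_i p_i\min\{1,\sigma_i\}$.

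Round the assignment by Proposition 8, and give each exceptional item its own bin. Multiply the layout weights by $1+\varepsilon$ and round them up. Add $c_0$ boxes of each shape in separate bins. Proposition 6 then packs all assigned items. ∎

*Proof of Lemma 5.* Enumerate the at most $K^d$ boxes in the same way, together with their designated axes. Permit an item in a box only if its side in the designated axis is at most $\mu$. Find a most profitable fractional assignment with all loads at most $1-3\varepsilon$. For the right guess, this loses only a factor $1-O(\varepsilon)$.

A permitted pair has capacity at least $\lfloor1/(K\mu)\rfloor$. So for small $\mu$, Proposition 8 gives an integral assignment with loads at most $1-2\varepsilon$.

Cut each box along its designated axis into $L=\lceil2c_0/\varepsilon\rceil$ equal layers. The capacity of a layer is at least $(1-KL\mu)/L$ times that of the box. If $KL\mu\le\varepsilon/2$, the number of layers used by Proposition 6 is at most
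$$\frac{(1+\varepsilon)(1-2\varepsilon)}{1-\varepsilon/2}\,L+c_0\le L.\qquad∎$$

## 4 Giving structure to the packing

We now show that the objects sought by the two subroutines exist. The first statement holds for every $d\ge2$.

**Lemma 9 (structural lemma).** *There is a bounded $K$ with the following property. Consider finitely many packings with nonnegative weights of sum $\lambda$, and let $x_i$ be the total weight of the packings containing item $i$. Then some $K$-regular plan of cost $(1+O(\varepsilon))\lambda$ supplies*

- *at least $\gamma^{d-1}x_i$ to every item $i$; and*
- *at least $\gamma^{d-2}\big(1-\frac{1-\gamma}{d}\big)x_i$ to every item $i$ that has a side of length at most $\varepsilon$.*

Section 4.1 constructs the distortion, and Section 4.2 deals with the undistorted axis. Section 4.3 combines them to prove Lemma 9. Section 4.4 gives the counterpart for a single bin.

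### 4.1 Distorting one axis

Call an interval in $[0,1]$ *ordinary* if it is not contained in the $2\varepsilon$-neighbourhood of any of the points $0,\frac12,1$.

**Lemma 10.** *There are a bounded integer $M$ and a random nondecreasing map $\psi:[0,1]\to\{0,\frac1M,\dots,1\}$ such that every ordinary interval $[l,r]$ of length $w>0$ satisfies*
$$\mathbb E\left\lfloor\frac{\psi(r)-\psi(l)}{w}\right\rfloor\ \ge\ \gamma-O(\varepsilon).$$
*If $w\le\varepsilon$, the expectation is at least $1-O(\varepsilon)$.*

We first define a random map $\varphi$ with real values. Let $\eta=\varepsilon^2$, and write $\langle y\rangle=\min\{1,\max\{0,y\}\}$. The *mirror image* of a map $\varphi$ is $x\mapsto1-\varphi(1-x)$. Probabilities are given as weights out of $25$.

- **Step**, of weight $12$. Choose $\xi$ uniformly in $[0,1]$, and let $\varphi(x)=\mathbf 1[x>\xi]$.
- **Four doublings**, of weight $\frac32$ each. These are
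$$\varphi^+(x)=\langle(2+\eta)x\rangle,\qquad \varphi^-(x)=\langle(2+\eta)x-\eta\,\mathbf 1[x\le\tfrac13]\rangle,$$
and their mirror images.
- **Two cuts**, of weight $\frac72$ each. Choose $\xi$ uniformly in $[\frac12,\frac{19}{24}]$, and put
$$g(x)=(1+\eta)x-\eta\,\mathbf 1\big[x\notin[\tfrac12,\xi]\big].$$
The cuts are $x\mapsto\langle\sup_{y\le x}g(y)\rangle$ and its mirror image.

Every doubling and every cut is then reset to $0$ on $[0,\eta]$ and to $1$ on $[1-\eta,1]$. All these maps are nondecreasing.

For an interval $I=[l,r]$ of length $w$, write $\Delta=\varphi(r)-\varphi(l)$. We say that $\varphi$ *gives $n$ copies* to $I$ if
$$nw\le1\qquad\text{and}\qquad\Delta\ge\min\{1,(n+\eta/6)w\}.$$
The margin $\eta/6$ will pay for rounding to a grid.

**Proposition 11.** *The weighted number of copies given to an ordinary interval is at least $16-O(\varepsilon)$. If $w\le\varepsilon$, it is at least $25-O(\varepsilon)$.*

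*Proof.* By symmetry assume $l+r\le1$, so $l<\frac12$. Let $S,D,C$ be the contributions of the step, the doublings and the cuts. In bounds on these three quantities we suppress additive errors $O(\eta)$.

*The step.* We have $S=12w\lfloor1/w\rfloor$. Hence:

- $S\ge\max\{9,\ 6+12w\}$ if $w\le\frac13$;
- $S=24w$ if $\frac13<w\le\frac12$;
- $S=12w$ if $w>\frac12$.

*The cuts.* The weight of each cut is spread over the values of $\xi$ with density $12$. Consider the unmirrored cut. It agrees with $g$ on $(\eta,1-\eta)\setminus(\xi,\xi+\eta]$, and it is at least $g$ on $(\eta,1]$.

If $l\le\eta$, this cut gives a copy whenever $r\in[\frac12,\xi]$. If $l>\eta$, it gives a copy unless $\frac12\le l\le\xi<r$ or $l\in(\xi,\xi+\eta]$. Applying these two statements to $I$ and to its reflection, we obtain:

| Position of $I$ | Lower bound on $C$ |
|---|---|
| $l\le\eta$ and $r\le\frac12$ | $\min\{\frac72,\ 6-12w\}$ |
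| $l>\eta$ and $r\le\frac12$ | $\max\{\frac72,\ 7-12w\}$ |
| $l\le\eta$ and $\frac12<r<1-\eta$ | $13-12w$ |
| $l>\eta$ and $r>\frac12$ | $7$ |

In the first two rows, the mirrored cut fails with weight at most $12\,\lvert I\cap[\frac5{24},\frac12]\rvert$. In the third row, the unmirrored cut fails with weight at most $12(r-\frac12)$.

*The doublings, when $r\le\frac12$.* If $l>\eta$ and $r\le\frac12-\eta$, both $\varphi^+$ and $\varphi^-$ give two copies. Otherwise $w>\varepsilon$, because $I$ is ordinary. Both maps then have $\Delta\ge2w-O(\eta)$ and give at least one copy. Moreover:

- $\varphi^+$ gives two copies whenever $r\le\frac12-\eta$.
- $\varphi^-$ gives two copies whenever $l\le\frac13<r$. Indeed, $\varphi^-(r)=\langle(2+\eta)r\rangle\ge2r$, and $\varphi^-(l)$ is either $0$ or at most $2l-\frac23\eta$.

*The doublings, when $\frac12<r<1-\eta$.* Put $z=1-l-r\ge0$, so that $1-2l=w+z$. If $l\le\frac13$, then $\varphi^-$ has $\Delta\ge\min\{1,\,w+z+\eta(1-l)\}$ and gives a copy. So $D\ge\frac32$ in this case.

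If $l\le\frac14$, a second doubling also gives a copy, so that $D\ge3$:

- When $z\ge\eta/2$, the map $\varphi^+$ has $\Delta\ge w+z-\eta l\ge w+\eta/4$.
- When $z<\eta/2$, we have $1-r\le\frac13$. The mirror image of $\varphi^-$ then has $\Delta\ge\min\{1,\,w-z+\frac23\eta\}\ge\min\{1,\,w+\eta/6\}$.

*Adding up.* If $r\ge1-\eta$, then $l\le\eta$. Every doubling and every cut gives a copy, and the total is $25$. The remaining cases are listed below, with a lower bound in each entry.

| Position of $I$ | Subcase | $S$ | $D$ | $C$ |
|---|---|---|---|---|
| $l\le\eta$, $r\le\frac12$ | $r\le\frac13$ | $\max\{9,6+12w\}$ | $\frac92$ | $\min\{\frac72,6-12w\}$ |
| | $\frac13<r\le\frac12-\eta$ | $24w$ | $6$ | $6-12w$ |
| | $r>\frac12-\eta$ | $12$ | $\frac92$ | $0$ |
| $l>\eta$, $r\le\frac12$ | $w\le\frac13$ | $6+12w$ | $3$ | $7-12w$ |
| | $w>\frac13$, so $l<\frac13<r$ | $8$ | $\frac92$ | $\frac72$ |
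| $l\le\eta$, $r>\frac12$ | | $12w$ | $3$ | $13-12w$ |
| $l>\eta$, $r>\frac12$ | $w\le\frac13$ | $9$ | $0$ | $7$ |
| | $\frac13<w\le\frac12$, so $l<\frac13$ | $8$ | $\frac32$ | $7$ |
| | $w>\frac12$, so $l<\frac14$ | $6$ | $3$ | $7$ |

Every row sums to at least $16$. For the second row, use $w\ge\frac13-\eta$.

Finally, an ordinary interval with $w\le\varepsilon$ and $l+r\le1$ has $l>\eta$ and $r\le\frac12-\eta$. For such an interval $S\ge12-12\varepsilon$, $D=6$ and $C\ge7-12\varepsilon$. ∎

*Proof of Lemma 10.* Let $q=6/\eta$ and $M=q^{2q}$. Independently of $\varphi$, choose $t\in\{1,\dots,q\}$ and $U\in[0,1)$ uniformly. Put $M_t=q^{2t}$ and
$$\psi(x)=\lfloor M_t\varphi(x)+U\rfloor/M_t .$$
This rounding fixes the values $0$ and $1$. It changes each increment by less than $1/M_t$, and it preserves increments in expectation over $U$.

Fix a map $\varphi$ that gives $n$ copies to $[l,r]$. If $\Delta=1$, then the floor in the lemma is at least $n$. Otherwise $\Delta\ge(n+1/q)w$, and we distinguish two cases.

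- If $w\ge q/M_t$, the rounded increment is at least $nw$.
- If $w\le1/(qM_t)$, the rounded increment is either zero or at least $qw$. Taking the floor then loses at most a $1/q$ fraction, so the expected floor is at least $(1-1/q)n$.

One of these cases applies for all but at most one value of $t$. The lemma now follows from Proposition 11. ∎

### 4.2 Thickening flat boxes

One axis will be left undistorted. We call it the *free axis*. The side of a box along it is the *height* of the box, and the other sides form its *cross-section*.

**Proposition 12.** *Consider a layout whose coordinates in the non-free axes are multiples of $1/Q$. Call a box flat if its height is less than $\delta$. There is a random layout, with a number of boxes at most some $N(Q,\delta)$, such that:*

- *all non-flat boxes are unchanged;*
- *each flat box is replaced by a possibly empty set of boxes with the same cross-section, whose expected total height is its original height; and*
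- *for any fixed set of flat boxes, the total volume of their replacements has variance at most $1/Q$.*

*Proof.* There are at most $Q^{d-1}/\delta$ non-flat boxes. Subdivide the free axis at their endpoints and at all multiples of $1/Q$. In each resulting interval choose a uniform point, independently. Replace the flat boxes over this interval by the cross-sections present at the chosen point, extended over the whole interval.

The result is a layout, with at most $Q^{d-1}$ new boxes per interval. Expected heights are preserved. An interval of length $h\le1/Q$ contributes volume between $0$ and $h$, so the variance is at most $\sum h^2\le1/Q$. ∎

### 4.3 Proof of the Structural Lemma

*Proof of Lemma 9.* We first treat one packing of weight $1$. Choose the free axis uniformly at random, and take $M$ from Lemma 10.

*Discarding a small volume.* For $\delta>0$ let $K(\delta)=\lceil\max\{M,\ 1/\delta,\ N(M,\delta)/\varepsilon\}\rceil$. Define $\delta_1=\varepsilon$ and $\delta_{t+1}=\varepsilon/K(\delta_t)$. For some $t\le1/\varepsilon$, the items with height in $(\delta_{t+1},\delta_t)$ have total volume at most $\varepsilon$. Discard them, and write $\delta=\delta_t$ and $K'=K(\delta)$.

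Also discard every item whose projection on some axis is not ordinary. These items lie in $3d$ slabs of thickness at most $4\varepsilon$. By (2), all discarded items can be given supply $1$ at cost $O(\varepsilon)$.

*Distortion.* Apply independent copies of $\psi$ to the non-free axes. Each item $i$ becomes a possibly degenerate box, which we allocate to $i$. Since the maps are monotone, the nondegenerate boxes form a layout.

By independence, the expected capacity of the box of $i$ is at least $\gamma^{d-1}-O(\varepsilon)$. Suppose that $i$ has a side of length at most $\varepsilon$. That side lies in a distorted axis with probability $1-1/d$, so the expected capacity is at least
$$\tfrac1d\,\gamma^{d-1}+\big(1-\tfrac1d\big)\gamma^{d-2}-O(\varepsilon).$$

*Thickening.* Apply Proposition 12 with $Q=M$. Define the *relaxed capacity* in the same way as $\kappa$, but without the floor in the free axis. Before thickening it equals $\kappa$, and thickening preserves its expected total for every item.

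Delete the boxes of height less than $1/K'$. Their total volume is at most $\varepsilon$. The relaxed capacity of a box, multiplied by the volume of its item, is at most the volume of the box. Hence (2) compensates for these deletions at cost $O(\varepsilon)$.

In a remaining box, the item either has the full height of the box or has height at most $\varepsilon/K'$. So the true capacity is at least $1-\varepsilon$ times the relaxed one.

*Forming a plan.* Do this for every given packing, with its weight. By Carathéodory's theorem, finitely many outcomes suffice to reproduce the expected cost and supplies. After multiplying all weights by $1+O(\varepsilon)$, we have a plan with the required cost and supplies. All its sides are at least $1/K''$ for a bounded $K''$. It remains to bound the number of heights.

*Linear grouping.* Let $q=(K'')^d/\varepsilon$. Fix a free axis and a cross-section, and let $m$ be the weighted number of the corresponding boxes. Arrange these boxes along $[0,m]$ by nonincreasing height, each occupying a length equal to its weight. Call the heights at positions $m/q,2m/q,\dots,m$ *thresholds*. Shrink every box to the largest threshold not exceeding its height.

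The box at position $x$ is still at least as high as the original box at position $x+m/q$. We can therefore shift the allocation by $m/q$ towards the higher boxes. The allocation of the initial segment of length $m/q$ is moved to new whole-bin boxes. No supply decreases.

Each layout has at most $(K'')^d$ boxes, so over all cross-sections the cost grows by a factor of at most $1+\varepsilon$. At most $dM^{d-1}q+1$ shapes remain. ∎

### 4.4 The case of a single bin

With only one bin, extra copies of an item are of no use, and no profitable item may be dismissed because its volume is small.

**Lemma 13.** *Let $d\ge3$. There are positive constants $\delta_t$ and $K_t$, depending only on $d$ and $\varepsilon$, with $\delta_{t+1}\le\mu_0(K_t)$, such that the following holds. For every packing $P$ there are $t\le1/\varepsilon$ and a $(K_t,\delta_{t+1})$-assignment of profit at least*
$$p(P_{\rm thin})/R_d-O(\varepsilon)\,p(P),$$
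*where $P_{\rm thin}$ consists of the items of $P$ with a side shorter than $\delta_t$.*

*Proof.* Given $\delta$, we shall choose constants $M,\alpha,\beta,Q,N,K$ in this order. We then take $\mu\le\mu_0(K)$ sufficiently small in terms of all of them. Starting from $\delta_1=\varepsilon$, this defines $K_t=K$ and $\delta_{t+1}=\mu$ from $\delta_t=\delta$.

Associate with each item its $d$ sides and the $4d$ distances between its faces and the parallel walls of the bin. For some $t\le1/\varepsilon$, the items with one of these numbers in $(\mu,\delta)$ have profit $O(\varepsilon)p(P)$. Discard them, together with all items outside $P_{\rm thin}$.

Every side is now *short* (at most $\mu$) or *long* (at least $\delta$), and every item has a short side. An item is *at* a wall if its distance from that wall is at most $\mu$. Let $E_0$ consist of the items that are at a wall in an axis in which they are short. Their total volume is at most $4d\mu$. Set them aside.

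*Creating slack.* A *choice* $\omega$ consists of a slab axis $s$, a different free axis $f$, and one of the two walls in each axis other than $f$. An item *survives* $\omega$ if it is at none of the chosen walls, with one exception: in an axis other than $s$ and $f$, it is allowed to be at both walls.

Take $\omega$ uniformly at random. An item outside $E_0$ is at neither wall in its short axis. Suppose that it is at both walls in $d-1-m$ axes. In the remaining $m$ axes, the worst case is that it is at exactly one wall. Conditioning on $s$, we find that it survives with probability at least
$$\frac{2^{-m}}{d}\left[\Big(1+\frac m{d-1}\Big)+m\Big(1+\frac{m-1}{d-1}\Big)\right]
=\frac{2^{-m}}d\Big(m+1+\frac{m^2}{d-1}\Big).$$
This expression equals $1/d$ at $m=0$ and is nonincreasing for $m\ge1$. At $m=d-1$ it equals $2^{1-d}(2d-1)/d$. So it is always at least $1/R_d$.

We next fix $\omega$ and assign to boxes all of its survivors except a set of small volume.

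*Rounding the non-free axes.* Consider an axis other than $f$, and suppose that its chosen wall is at $0$. Extend the survivors that are at both walls to $[0,1]$. They already overlap all other survivors in this axis, so this creates no intersections.

All other projections lie in $[\delta,1]$. Stretch this interval affinely onto $[\delta/2,1]$. A long projection gains at least $\delta^2/2$. For $M=\lceil4/\delta^2\rceil$, its image therefore contains an interval that has endpoints on the grid $\frac1M\mathbb Z$ and is at least as long as the original. Use that interval. Keep each short projection at its original length, inside its image.

Every survivor now has its own box. In axis $s$, a slab of thickness $\delta/2$ is empty.

*Rounding the free axis.* The *type* of a survivor records which of its sides are short, and the grid lengths of its long non-free sides. There are at most $T=2(M+1)^{d-1}$ types.

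Consider a type with long height. Each of its cross-sections has measure at most $\mu$, and their total measure is at most $1/\delta$. Sort its items by nonincreasing height. Split them into consecutive groups of cross-section measure between $\alpha$ and $\alpha+\mu$; the last group may be smaller.

Shrink the boxes of each group to the least height in the group, and reserve them for the items of the next group. The items of the first group stay unassigned. Their volume is at most $2\alpha$.

A *class* is either such a group of boxes together with the items for which it is reserved, or a type with short height together with its own boxes. There are at most $C=T(1+1/(\alpha\delta))$ classes. Define the *rounded volume* of an item by enlarging its long sides to those of its class. In every class, the total rounded volume of the items exceeds the total volume of the boxes by at most $\mu$.

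*Thickening.* Let $Q$ be a multiple of $M$. In each non-free axis, independently sample one uniform point from each cell of the grid $\frac1Q\mathbb Z$. Map $x$ to $1/Q$ times the number of samples in $[0,x]$.

These monotone maps fix all grid points, and hence all long sides. They preserve the expected volume of every box. Changing one sample changes the contents of only one slice of thickness $1/Q$.

Then apply Proposition 12, and let $N=N(Q,\delta)$. The total volume of the boxes of a class keeps its expectation, and by the Efron–Stein inequality and Proposition 12 it has variance at most $d/Q$. Take $Q>dC/\beta^2$. By Chebyshev's inequality, there is an outcome in which no class loses more than $\beta$ in volume. Fix such an outcome.

Take an integer $K\ge\max\{Q,\ N/\beta,\ 2/\delta\}$, and delete the boxes of height less than $1/K$. This removes volume at most $\beta$.

*Assigning the survivors.* A remaining box $b$ has the long sides of its class, and all its sides are at least $1/K$. So items of its class with total rounded volume at most $(1-dK\mu)\operatorname{vol}(b)$ have load at most $1$ on $b$. Each item has rounded volume at most $\mu$. Filling the boxes greedily therefore leaves unassigned, in each class, a volume of at most
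$$\mu+2\beta+dK\mu+N\mu\le3\beta.$$
For each box, designate an axis in which its class is short.

Put $\beta=\alpha T/C$. Then the set $E_\omega$ of unassigned survivors has volume at most $5\alpha T$.

*Filling the slab.* Let $E=E_0\cup\bigcup_\omega E_\omega$. This set does not depend on the choice. There are at most $d^22^d$ choices, so for small enough $\alpha$ and $\mu$ we have $\operatorname{vol}(E)\le2^{-d-1}\delta$.

For each $\omega$, add the empty slab as one more box, with designated axis $s$. Assign to it all still unassigned items of $E$ that are short in axis $s$. By (1), its load is at most $1$.

Every $\omega$ now gives a $(K,\mu)$-assignment. An item of $E$ is assigned with probability at least $1/d\ge1/R_d$. Any other item is assigned whenever it survives. Averaging over $\omega$ completes the proof. ∎

## 5 The algorithms

We now combine the subroutines of Section 3 with the structure found in Section 4.

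### 5.1 Bin packing

Call an item *large* if all its sides exceed $\varepsilon$. Lemma 9 supplies less to large items than to the others. We make up the difference by randomized rounding, following [1, 3].

*Proof of Theorem 1.* Put
$$\lambda_d=\gamma^{-(d-2)}\,\frac{25d}{25d-9},\qquad\pi=\lambda_d\gamma^{d-1}=\frac{16d}{25d-9}.$$

A bin holds at most $\varepsilon^{-d}$ large items. We can therefore list all packable sets of large items, and compute an optimal fractional cover of the large items by these sets. Its value $z$ is at most $\mathrm{OPT}$.

Draw $\lceil z\ln(1/\pi)\rceil$ sets independently, with probabilities proportional to their weights, and use one bin for each. Each large item remains unpacked with probability at most $\pi$. Let $S$ be the set of all unpacked items.

Run Lemma 4 on $S$ with unit profits, for each $L=1,\dots,|S|$. Keep the smallest packing that contains all of $S$. One exists, because $|S|$ whole-bin boxes form a regular plan.

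For the analysis, put $\pi_i=\pi$ for large items and $\pi_i=1$ for the others. Apply Lemma 9 to the bins of an optimal solution, each with weight $\lambda_d$. We obtain a $K$-regular plan of cost $(1+O(\varepsilon))\lambda_d\mathrm{OPT}$ that supplies at least $\pi_i$ to each item $i$. Decrease the allocation so that the supply is exactly $\pi_i$ and only pairs of positive capacity are used. Then $u_{ib}/\pi_i\le1$.

Giving each $i\in S$ the allocation $u_{ib}/\pi_i$ raises its supply to $1$. This requires a weight
$$X_b=\sum_{i\in S}u_{ib}/\pi_i$$
of boxes of shape $b$, and $\mathbb E X_b\le n_b$. Changing one draw changes $X_b$ by at most $\varepsilon^{-d}$. By the Efron–Stein inequality,
$$\mathbb E\max\{0,X_b-n_b\}\le O\big(\varepsilon^{-d}\sqrt{\mathrm{OPT}+1}\big).$$

Provide the excess through layouts consisting of one box. As there are at most $K$ shapes, the expected extra cost is at most $\varepsilon\,\mathrm{OPT}$ plus a bounded constant. By Lemma 4, the expected total number of bins is at most
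$$\big(\ln(1/\pi)+\lambda_d+O(\varepsilon)\big)\mathrm{OPT}+c.\qquad∎$$

### 5.2 Strip packing

When all items are short in a common axis, the Structural Lemma can be applied to cross-sections. This saves one factor $\gamma$.

**Proposition 14.** *Let $d\ge3$. Suppose that items with last side at most $\varepsilon$ fit into $[0,1]^{d-1}\times[0,\lambda]$. Then, for a bounded $K$, some $K$-regular plan of cost $(1+O(\varepsilon))\lambda$ supplies at least $\gamma^{d-2}$ to each of them.*

*Proof.* The cross-sections perpendicular to the last axis form finitely many $(d-1)$-dimensional packings. Weight each by the length over which it occurs. The total weight is $\lambda$, and $x_i=s_{id}$.

Apply Lemma 9 in dimension $d-1$, and give every box last side $1$. This multiplies each capacity by $\lfloor1/s_{id}\rfloor\ge(1-\varepsilon)/s_{id}$. Finally, divide all weights by $1-\varepsilon$. ∎

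*Proof of Theorem 3.* Scale the last axis by $\varepsilon$. Apply Proposition 14 and multiply the weights by $\gamma^{-(d-2)}$. This gives a regular plan that supplies at least $1$ to every item and has cost $(1+O(\varepsilon))\gamma^{-(d-2)}\,\varepsilon\,\mathrm{OPT}$.

Pack all items into bins by Lemma 4, trying all values of $L$ as before. Stack the bins and undo the scaling. ∎

### 5.3 Knapsack

*Proof of Theorem 2.* For any constant $\delta>0$, a packing contains at most $\delta^{-d}$ items whose sides are all at least $\delta$. A most profitable packing with that many items can be found by enumeration.

It thus suffices, for some constant threshold $\delta$, to recover a $1/\rho_d$ fraction of the profit of the other items in an optimal packing, up to an error of $O(\varepsilon)\mathrm{OPT}$. The better of the two solutions then has ratio $\rho_d+1+O(\varepsilon)$.

Lemmas 13 and 5, applied for each $t\le1/\varepsilon$, recover the fraction $1/R_d$.

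To recover the fraction $\gamma^{d-2}/d$, take $K$ from Proposition 14, and put $L=\lceil c_K/\varepsilon\rceil$ and $\delta=\varepsilon/L$. Consider the items of the optimal packing that have a side shorter than $\delta$. For some axis $j$, those with $s_{ij}<\delta$ carry at least a $1/d$ fraction of their profit.

Try every axis $j$. Keep only the input items with $s_{ij}<\delta$, and scale axis $j$ by $L$. The knapsack becomes a strip of height $L$, and the kept items have height at most $\varepsilon$.

For the right axis, Proposition 14 and Lemma 4 yield the required profit in $(1+O(\varepsilon))L$ bins. Keep the $L$ most profitable bins, stack them, and undo the scaling. This loses only a factor $1-O(\varepsilon)$.

For unit profits, let $\delta$ be the smallest threshold used above. If $\mathrm{OPT}\le\delta^{-d}/\varepsilon$, enumeration solves the instance exactly. Otherwise the items with all sides at least $\delta$ contribute at most $\varepsilon\,\mathrm{OPT}$, and the additive $1$ in the ratio disappears. ∎

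## 6 Conclusion

Harmonic rounding is not the limit for geometric packing in any dimension: once the rounding may depend on positions, the loss per axis drops from $1.691$ to $25/16$. We have not determined the best possible base, and we do not claim that any of our ratios is tight.

The constant in Lemma 10 is close to the limit of the method. Take an irrational $a\in(\frac13,\frac12)$. Under any monotone map with rational values, let $n$ and $n'$ be the numbers of copies of $[0,a]$ and $[a,1]$ that fit into their images. These numbers cannot both be positive, so $n+2n'\le2$. Hence $\gamma$ cannot be raised above $2/3$, and such distortions alone cannot give a base below $3/2$. Going further seems to require keeping some exact fits of the optimal packing.

For three-dimensional Knapsack, the factor $3$ arises because the freed slab serves thin items of only one orientation. Serving two orientations at once, as the L-packings of Gálvez et al. [9] do in the plane, is a natural next step.
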